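\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ddbar}{i\partial\bar{\partial}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title[Conical bounds for collapsed limits]{Conical bounds for collapsed limits of Calabi-Yau manifolds and K\"ahler-Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

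\begin{document}
\begin{abstract}
We study the twisted K\"ahler-Einstein metrics that arise on the polarized base of a Calabi-Yau fiber space as collapsed limits of Ricci-flat metrics and of K\"ahler-Ricci flows. We show that on a suitable resolution they are bounded above by a conical K\"ahler metric, whatever the singularities of the base and of the discriminant locus. This proves a conjecture of Tosatti-Zhang, without the logarithmic factor that it allows. We deduce that the Hausdorff measure of every subvariety of the limit space is computed cohomologically. The same results hold for singular K\"ahler-Einstein metrics on polarized klt varieties.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singularities of the metrics that appear as collapsed limits of Ricci-flat K\"ahler metrics and of the K\"ahler-Ricci flow. We begin with the two setups and with the conjecture that we will prove.

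\subsection{Calabi-Yau}\label{setupcy}
Let $M^m$ be a projective manifold with trivial canonical bundle, and let $\Phi:M\to N$ be the fiber space defined by a semiample line bundle, where $N$ is a normal projective variety of dimension $0<n<m$. The discriminant locus $D\subset N$ consists of the singular points of $N$ and the critical values of $\Phi$, and we put $N^\circ=N\backslash D$. Fix K\"ahler metrics $\omega_M$ and $\omega_N$ with rational cohomology classes, as in \cite{Sz}. As $t\to\infty$, the Ricci-flat metrics in the classes $\Phi^*[\omega_N]+e^{-t}[\omega_M]$ converge locally smoothly over $N^\circ$ to the pullback of a K\"ahler metric $\omega_{\rm can}=\omega_N+\ddbar\vp$ \cite{To,HT}. Here $\vp$ is bounded and solves
\begin{equation}\label{ma}
(\omega_N+\ddbar\vp)^n=e^{\lambda\vp}\Phi_*\mathcal{M},
\end{equation}
where $\lambda=0$ and $\mathcal{M}$ is a multiple of the Calabi-Yau volume form.

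\subsection{K\"ahler-Ricci flow}\label{setupkrf}
Now let $M^m$ be a compact K\"ahler manifold with $K_M$ semiample and Kodaira dimension $0<n<m$, let $\Phi:M\to N$ be the map to its canonical model, and let $\Phi^*\omega_N$ represent the canonical class. Over $N^\circ$, the normalized K\"ahler-Ricci flow converges to the pullback of the solution $\omega_{\rm can}$ of \eqref{ma}, where now $\lambda=1$ and $\mathcal{M}$ is a smooth volume form with Ricci form $-\Phi^*\omega_N$ \cite{ST,HLT}.

In both setups $\Ric(\omega_{\rm can})=-\lambda\omega_{\rm can}+\omega_{\rm WP}$, where $\omega_{\rm WP}\geq 0$ is the Weil-Petersson form. The metric completion $(Z,d_Z)$ of $(N^\circ,\omega_{\rm can})$ is the Gromov-Hausdorff limit of the metrics on $M$, by \cite{STZ} in the first setup and by \cite{LT,LTZ} in the second. Sz\'ekelyhidi \cite{Sz} showed that $Z$ is a noncollapsed RCD space homeomorphic to $N$, in which $D$ has Hausdorff codimension at least $2$.

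These results do not describe the metric tensor near $D$. By a \emph{resolution} we mean a projective morphism $\pi:\ti N\to N$ which is an isomorphism over $N^\circ$, with $\ti N$ smooth and $E=\pi^{-1}(D)=\bigcup E_i$ a simple normal crossings divisor. The following conjecture goes back to Tosatti-Zhang \cite{TZ}; see \cite[(1.4)]{LT} for this formulation.

\begin{conj}\label{conj}
There are a resolution, and a K\"ahler metric $\omega_{\rm cone}$ with conical singularities along $E$, such that
$$\pi^*\omega_{\rm can}\leq C\Big(1-\sum_i\log|s_i|_{h_i}\Big)^C\omega_{\rm cone},$$
where the $s_i$ are defining sections of the $E_i$ with $|s_i|_{h_i}\leq1$.
\end{conj}

It was known when $n=1$ \cite{GTZ2}, when $M$ is hyperk\"ahler \cite{TZ}, and when $N$ is smooth and the divisorial part of $D$ has simple normal crossings \cite{GTZ3}. In general it was known only with additional poles along the exceptional divisors \cite{GTZ3}; see also \cite{Br}. Li-Tosatti \cite[Theorem 1.4]{LT} showed that it holds if a certain divisor coming from the canonical bundle formula is $\pi$-ample.

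\subsection{Our results}
Our main result proves Conjecture \ref{conj}, and shows that the logarithmic factor is not needed.

\begin{thm}\label{main}
In either of the setups \ref{setupcy} and \ref{setupkrf}, there are a resolution $\pi:\ti N\to N$ and constants $C>0$ and $0<\alpha\leq1$ such that on $\ti N\backslash E$
\begin{equation}\label{cone}
\pi^*\omega_{\rm can}\leq C\omega_{\rm cone},
\end{equation}
where $\omega_{\rm cone}$ is a conical K\"ahler metric with angle $2\pi\alpha$ along every $E_i$.
\end{thm}

The proof does not identify $\pi$ or $\alpha$, and we do not treat irrational classes $[\omega_N]$.

For smooth $N$, Li-Tosatti \cite[Theorem 1.3]{LT} bounded the $(2n-2)$-dimensional Hausdorff measure of the Cheeger-Colding singular set, which is contained in $D$, by a dimensional constant times $\int_D\omega_N^{n-1}$. Having no logarithm in \eqref{cone} allows us to compute the measure exactly, for all $N$ and all subvarieties.

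\begin{thm}\label{measure}
In either setup, every irreducible subvariety $S\subset N$ of dimension $k$ is countably $2k$-rectifiable with respect to $d_Z$, and
$$\mathcal{H}^{2k}_{d_Z}(S)=\frac{1}{k!}\int_S\omega_N^k.$$
In particular $\mathcal{H}^{2n-2}_{d_Z}(D)=\frac{1}{(n-1)!}\int_{D^{(1)}}\omega_N^{n-1}$, where $D^{(1)}$ is the divisorial part of $D$.
\end{thm}

The fibration plays almost no role in the proofs. Together with the RCD theorem of Guo-Song-Sturm \cite{GSS}, they give the following.

\begin{thm}\label{ke}
Let $N$ be a projective variety with klt singularities, and $\omega$ a singular K\"ahler-Einstein metric on $N$ \cite{EGZ} in a rational K\"ahler class. Then Theorems \ref{main} and \ref{measure} hold for $\omega$, with $D$ the singular locus of $N$.
\end{thm}

Conical behavior of such metrics was previously established in special situations, such as log smooth pairs \cite{GP} and certain isolated singularities \cite{HS}.

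The earlier approaches to Conjecture \ref{conj} in \cite{GTZ3,LT} use the maximum principle on a fixed resolution. We work instead with all resolutions at once. If \eqref{cone} always fails, an ultrapower produces a long tangent vector $V$ whose logarithmic length is bounded on every resolution. Such a vector defines a derivation $\delta$ of a valued field, which does not increase absolute values. Applying $\delta$ to the coefficients of polynomial coordinates on a small metric ball gives a meromorphic vector field which extends $V$ and almost preserves the volume form. It is therefore close to the gradient of a harmonic function, and the gradient estimate prevents it from growing at smaller scales. The errors are powers of the scale, so they can be summed.

Section \ref{secthol} constructs polynomial coordinates, starting from the partial $C^0$ estimate of \cite{DS,LS,Sz,LTZ}. Section \ref{sectharm} compares harmonic vector fields at different scales, and section \ref{sectder} constructs them from derivations. The theorems are proved in sections \ref{sectproof} and \ref{sectmeas}. Our use of valued fields is inspired by Lipschitz stratifications \cite{Mo,HY} and by Temkin's seminorm on differentials \cite{Te}.

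\section{Holomorphic functions on small balls}\label{secthol}

\subsection{Admissible metrics}
Let $N^n\subset\mathbb{P}^q$ be projectively normal, let $L=\mathcal{O}_N(1)$, and let $\omega_N$ be the curvature of the Fubini-Study metric on $L$. Let $D\subsetneq N$ be a closed subvariety which contains the singular locus. We may assume that $D\neq\emptyset$, and we let $\sigma$ be the minimum of $1/2$ and the Fubini-Study distance to $D$. Uniform constants, which may change from line to line, are denoted by $C$ and $c$, and by $K$ when they are exponents.

\begin{defn}
A K\"ahler metric $\omega=\omega_N+\ddbar\vp$ on $N^\circ=N\backslash D$, with $\vp$ bounded, is \emph{admissible} if:
\begin{itemize}
\item[(A)] its completion, with the Riemannian measure, is a noncollapsed $\mathrm{RCD}(-C,2n)$ space, and the inclusion of $N^\circ$ extends to a homeomorphism of the completion with $N$; moreover $\omega\geq c\omega_N$, and $\omega^n/\omega_N^n\in L^p(\omega_N^n)$ for some $p>1$;
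\item[(B)] $\Ric(\omega)=-\lambda\omega+\theta$ with $\lambda\in\mathbb{R}$ and $\theta\geq0$, and the pullback of $\theta$ to any holomorphic disc in $N^\circ$ is at most $C$ times the Poincar\'e metric;
\item[(C)] $\omega^n\leq\sigma^{-K}\omega_N^n$ and $|\nabla^{\omega_N}\theta|_{\omega_N}\leq\sigma^{-K}$.
\end{itemize}
\end{defn}

\begin{lem}\label{adm}
The metrics in Theorems \ref{main} and \ref{ke} are admissible, up to scaling.
\end{lem}
\begin{proof}
For $\omega_{\rm can}$, property (A) is proved in \cite{Sz}, see also \cite[Theorem 2.1]{LTZ}; the $L^p$ bound is in \cite{ST}. Over a disc, after a finite \'etale cover of the fibers, $\theta=\omega_{\rm WP}$ is the curvature of the Hodge line bundle, so it is dominated by the pullback of the invariant metric of the period domain. That metric has negative holomorphic sectional curvature in the horizontal directions \cite{GS}, and (B) follows from the Ahlfors-Schwarz lemma. By the \L ojasiewicz inequality, $|\Lambda^nd\Phi|\geq\sigma^K$. Hence coordinate vector fields have lifts to $M$ whose derivatives are bounded by powers of $\sigma^{-1}$. The same is then true for the derivatives of $\Phi_*\mathcal{M}\geq c\omega_N^n$, which gives (C).

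In the K\"ahler-Einstein case $\theta=0$, and the volume bounds follow from the Monge-Amp\`ere equation \cite{EGZ}. The bound $\omega\geq c\omega_N$ is proved in \cite{CC}, and the rest of (A) in \cite{GSS}.
\end{proof}

From now on $\omega$ is admissible. Balls, gradients, integrals and the norm $|V|$ of a $(1,0)$-vector refer to $\omega$, and $|V|_N$ is the norm for $\omega_N$. For each resolution $\pi$ fix a smooth Hermitian norm $|\cdot|_\pi\geq|\cdot|_N$ on $T\ti N(-\log E)$. We will prove the following interpolation inequality.

\begin{thm}\label{interp}
There are a resolution $\pi$ and constants $C>0$ and $0<\alpha\leq 1$ such that
$$|V|\leq C|V|_N^{\alpha}\,|V|_\pi^{1-\alpha}\qquad\text{for all }V\in TN^\circ.$$
\end{thm}

This implies \eqref{cone}. Indeed, in coordinates where $E=\{x_1\cdots x_k=0\}$, it gives $|x_i\partial_{x_i}|\leq C|x_i|^\alpha$ for $i\leq k$, and $|\partial_{x_i}|\leq C$ for $i>k$.

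\subsection{Review of known estimates}
All radii are smaller than a fixed constant, suprema are essential suprema, and $\Delta=\omega^{i\bar j}\partial_i\partial_{\bar j}$. By (A) we have $\Vol B(x,r)\asymp r^{2n}$ and a Poincar\'e inequality. So for $u\geq0$ on $B(x,r)$ we have the mean value and weak Harnack inequalities \cite{BB}:
\begin{align*}
\sup_{B(x,r/2)}u&\leq C_p\Big(\fint_{B(x,r)}u^p\Big)^{1/p}&&\text{if $\Delta u\geq0$, for every $p>0$},\\
\Big(\fint_{B(x,r/2)}u^{p_0}\Big)^{1/p_0}&\leq C\inf_{B(x,r/2)}u&&\text{if $\Delta u\leq0$, for some $0<p_0\leq1$}.
\end{align*}
For any $u$ we have the gradient estimate \cite{Ji}
$$\sup_{B(x,r/2)}|\nabla u|\leq C\Big(r^{-1}\sup_{B(x,r)}|u|+r\sup_{B(x,r)}|\Delta u|\Big).$$
In particular, local potentials of $\omega$ are Lipschitz. There are also cutoff functions with $r|\nabla\zeta|+r^2|\Delta\zeta|\leq C$ \cite{MN}.

Since $\vp$ is bounded, proper analytic subsets have zero capacity. Thus bounded functions which are subharmonic off such a subset are subharmonic, holomorphic functions are harmonic, and we may integrate by parts with $L^2$ vector fields. An $L^2$ holomorphic function extends across such a subset, because $\omega\geq c\omega_N$ and $N$ is normal.

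Next is the partial $C^0$ estimate. We give $L^k$ the metric with curvature $k\omega$, and take $L^2$ norms with respect to $(k\omega)^n$.

\begin{thm}[\cite{Sz,LTZ}]\label{c0}
There is $k_0$ such that for every multiple $k$ of $k_0$ and every $s\in H^0(N,L^k)$ we have $|s|+k^{-1/2}|\nabla s|\leq C\|s\|$, and an orthonormal basis satisfies $c\leq\sum|s_j|^2\leq C$. Moreover, given $x\in N$ and $\ve>0$, there are arbitrarily small $r$ for which $\omega$ has a potential on $B(x,r)$ within $\ve r^2$ of $d_Z(x,\cdot)^2/2$.
\end{thm}

The first and last statements are \cite[Propositions 7 and 10]{Sz}, the latter applied to a tangent cone at $x$. The second is \cite[Theorem 3.2]{LTZ}. It is stated there for setup \ref{setupkrf}, but its proof uses only the RCD property and the results of \cite[\S2]{Sz}, whose hypotheses follow from (A) and (B).

\begin{lem}\label{moderate}
For $x\in N^\circ$, the intersection of $N$ with the Fubini-Study ball of radius $\sigma(x)^K$ about $x$ lies in a chart, given by a linear projection, in which the coefficients of $\omega$ and their first derivatives are bounded by $\sigma(x)^{-K}$.
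\end{lem}
\begin{proof}
The \L ojasiewicz inequality and the implicit function theorem give the chart. In it $c\,\omega_E\leq\omega\leq\sigma^{-K}\omega_E$ by (A) and (C), where $\omega_E$ is Euclidean. Let $\Gamma$ denote the Christoffel symbols of $\omega$. By (B) and (C), Calabi's computation gives
$$\Delta|\Gamma|^2\geq|\nabla\Gamma|^2+|\ov\nabla\Gamma|^2-\sigma^{-K}(|\Gamma|^2+1),\qquad \Delta\,\mathrm{tr}_{\omega_E}\omega\geq c|\Gamma|^2-\sigma^{-K}.$$
Now apply the maximum principle to $\zeta^2|\Gamma|^2+\sigma(x)^{-K'}\mathrm{tr}_{\omega_E}\omega$, with $\zeta$ a Euclidean cutoff and $K'$ large.
\end{proof}

\subsection{Finite maps}
Given $x$ and $r$, let $k\asymp r^{-2}$ be the largest number of the form $2^jk_0$ with $kr^2\leq c$. Let $s$ be a unit section of $L^k$ for which $|s(x)|$ is maximal. By Theorem \ref{c0}, $|s|>c'$ on $B(x,r)$ if $c$ is small. Let $\Omega_{x,r}$ be the component of $\{|s|>c'\}$ through $x$. It is Stein, being a component of a sublevel set of a psh exhaustion of $\{s\neq0\}$. Each of its points is the center of a ball of radius comparable to $r$ on which $|s|>c'/2$. Since $\|s\|=1$, this bounds its diameter. Thus $\vp_{x,r}=-k^{-1}\log|s|^2$ is a potential of $\omega$, and
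\begin{equation}\label{stein}
B(x,r)\subset\Omega_{x,r}\subset B(x,Cr),\qquad |\vp_{x,r}|+r|\nabla\vp_{x,r}|\leq Cr^2\ \text{ on }\Omega_{x,r}.
\end{equation}
We fix once and for all $C_0\geq16$ such that $\Omega_{x,4r}\subset B(x,C_0r/2)$.

We will use the following estimate of Donnelly-Fefferman type \cite{DF}.

\begin{lem}\label{dbar}
Let $\psi\leq0$ be psh and smooth on the complement of an analytic set in a neighborhood of $\ov\Omega_{x,r}$, and let $T\geq1$. If $F\db\psi$ is $\db$-closed and $F$ is supported in $\{\psi\geq-2T\}$, then we can solve $\db u=F\db\psi$ on $\Omega_{x,r}$ with
$$\int_{\Omega_{x,r}}|u|^2e^{-\psi/T}\leq CT^2\int_{\Omega_{x,r}}|F|^2.$$
\end{lem}
\begin{proof}
The complement in $\Omega_{x,r}$ of $D$ and of the analytic set has a complete K\"ahler metric, so Demailly's $L^2$ estimate \cite[Theorem 4.1]{De} applies. Use the weight $\psi/T+e^{\psi/T}+r^{-2}\vp_{x,r}$. The last two terms are bounded, the last one compensates for the Ricci curvature, and $\ddbar e^{\psi/T}\geq e^{-2}T^{-2}i\partial\psi\wedge\db\psi$ on the support of $F$.
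\end{proof}

\begin{lem}\label{finite}
There are $\tau_0,\nu,\beta\in(0,1)$ such that for all $x$ and $r$ there is a holomorphic map $z:B(x,r)\to\C^n$, with $z(x)=0$ and $|\nabla z|\leq C$, that has the following properties.
\begin{itemize}
\item[(a)] For $\tau\leq\tau_0$, the component $U_\tau$ of $\{|z|<\tau r\}$ through $x$ lies in $B(x,r/2)\cap B(x,C\tau^\nu r)$.
\item[(b)] If $J=|dz_1\wedge\dots\wedge dz_n|$, then $\Vol(\{J^2<t\}\cap B(x,r/C_0))\leq Ct^\beta r^{2n}$ for all $t>0$.
\end{itemize}
\end{lem}
\begin{proof}
Let $s$ and $k$ be as above for the radius $2r$. Let $l$ be a large integer, and $s_0,s_1,\dots$ an orthonormal basis of $H^0(L^{lk})$ with $s_j(x)=0$ for $j\geq1$. The map $F=(s_j/s^l)_j$ satisfies $|F|+r|\nabla F|\leq C_l$ on $B(x,r)$, and $|F(x)|\geq c_l$. Where $|F-F(x)|<|F(x)|/4$ we have $|s_0|\geq c$, with $c$ independent of $l$. As in the proof of \eqref{stein}, the component of this set through $x$ therefore lies in $B(x,r/4)$, once $l$ is fixed large enough.

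Project $F-F(x)$ orthogonally to the span of its values on a sufficiently fine net in $B(x,r)$, and multiply by a constant. This gives a map $G$ to a space of bounded dimension, with $G(x)=0$ and $|\nabla G|\leq C/r$, such that the component $U$ of $\{|G|<1\}$ through $x$ lies in $B(x,r/4)$. The map $G$ is proper and finite from $U$ to the unit ball. Its image is an $n$-dimensional analytic set of bounded volume, and such sets form a compact family \cite{Bi}. Hence there are an orthogonal projection $P$ to $\C^n$ and $0<a<1$ such that $|PG|>\tau_0$ on $U\cap\{|G|=a\}$, with $\tau_0$ uniform. Put $z=rPG$. Then $U_{\tau_0}\subset B(x,r/4)$. For $\tau\leq\tau_0$, the map $z$ exhibits $U_\tau$ as a branched cover of the ball of radius $\tau r$. Its degree is at most $m_0:=C\tau_0^{-2n}$, because $J\leq C$.

Suppose that $U_\tau\subset B(x,\rho)$, and let $z'$ be the map just constructed for $B(x,\rho)$. On $U_\tau$, each component $f$ of $z'$ satisfies an equation $Q(z,f)=0$. Here $Q$ is monic in $f$ of degree $m_1\leq m_0$, and the coefficient of $f^{m_1-j}$ is holomorphic in $z$ and bounded by $(C\rho)^j$. By the Schwarz lemma, $|Q(0,f)|\leq C\vartheta\rho^{m_1}$ on $U_{\vartheta\tau}$. So $f$ stays within $C\vartheta^{1/m_0}\rho$ of the roots of $Q(0,\cdot)$. As $U_{\vartheta\tau}$ is connected and $f(x)=0$, we get $|z'|\leq C\vartheta^{1/m_0}\rho$ there. For a small uniform $\vartheta$ this gives $U_{\vartheta\tau}\subset B(x,\rho/2)$, and (a) follows by iteration.

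By (B), the function $\psi=\log J^2+\lambda\vp_{x,r}-C\leq0$ is psh. Since $z(U_{\tau_0})$ is a ball of radius $\tau_0r$, we have $\sup_{B(x,r/2)}\psi\geq-C$. The weak Harnack inequality gives $\Vol(\{\psi<-T\}\cap B(x,r/2))\leq CT^{-p_0}r^{2n}$. Let $\chi$ be a cutoff function of $\psi/T$, equal to $1$ for $\psi\geq-T$ and to $0$ for $\psi\leq-2T$. By Lemma \ref{dbar} we can solve $\db u=\db\chi$ on $\Omega_{x,4r/C_0}$ with $\int|u|^2e^{-\psi/T}\leq CT^{-p_0}r^{2n}$. For large uniform $T$, the holomorphic function $\chi-u$ is close to $1$ in $L^2$, so $|\chi-u|\geq1/2$ on $B(x,r/C_0)$. Since $\int|\chi-u|^2e^{-\psi/T}\leq Cr^{2n}$, we obtain (b) with $\beta=1/T$.
\end{proof}

Part (a) is a scale-invariant relative of the H\"older estimates in \cite{GKSS,GSS2,LTZ}.

\subsection{Polynomial approximation}
Fix an affine chart $N_a=N\cap\C^q$, with coordinates $w$, and a bounded open subset of it in which all our points will lie. Finitely many such subsets cover $N$. A \emph{polynomial} is the restriction to $N_a$ of a polynomial in $w$. We write $\vp_a=\log(1+|w|^2)+\vp$, which is a potential of $\omega$ on $N_a$.

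\begin{prop}\label{runge}
Given $\eta,A>0$, there is $d$ with the following property. If $r<1/d$ and $f$ is holomorphic on $B(x,r)$ with $|f|\leq1$, then there is a polynomial $p$, of degree at most $d$ and with coefficients at most $r^{-d}$, such that $|f-p|\leq r^A$ on $B(x,r^{1+\eta})$. If $x\in N^\circ$ we can also arrange that $dp(x)=df(x)$.
\end{prop}
\begin{proof}
Put $R=r^{1+\eta}$. Call a polynomial map \emph{moderate} if its degree and number of components are at most $d$ and its coefficients are at most $R^{-d}$, for some $d$ independent of $x,r,f$. Call a radius $\rho$ \emph{good} if there is a moderate map $G$ with $G(x)=0$ such that:
\begin{itemize}
\item the component $U$ of $\{|G|<1\}$ through $x$ lies in $B(x,\rho)$;
\item $|G|\leq R^a$ on $B(x,R)$, for a uniform $a>0$.
\end{itemize}

\medskip
{\bf Claim.} If $\rho$ is good and $f$ is holomorphic on $B(x,\rho)$ with $|f|\leq1$, then for any $A$ there is a moderate $p$ with $|f-p|\leq R^A$ on $U\cap\{|G|\leq R^{a/2}\}$, and with $dp(x)=df(x)$ if $x\in N^\circ$.

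\medskip
Let $\chi$ be a cutoff function of $|G|$ on $U$, equal to $1$ for $|G|\leq1/2$ and extended by zero. On $U$ we have $|\nabla G|\leq CR^{-d}$. Fix an integer $l>\lambda$ with $l\geq1$, and let $k>n$. By \cite{De} we can solve $\db u=f\db\chi$ on $N_a\backslash D$ with
$$\int|u|^2|G|^{-2k}e^{-l\vp_a}\leq C_kR^{-2d}.$$
Then $p=\chi f-u$ extends to a section of $L^{l+kd}$ whose $L^2$ norm is bounded by a power of $R^{-1}$, so $p$ is moderate. If $x\in N^\circ$, the singular weight forces $du(x)=0$. If $y\in U$ and $|G(y)|\leq R^{a/2}$, then on $B(y,cR^{d+a})$ the function $u$ is holomorphic and $|G|\leq2R^{a/2}$. The mean value inequality gives $|u(y)|^2\leq C_kR^{ka-2d-2n(d+a)}$. Taking $k$ large proves the Claim.

It remains to show that $r$ is good. A fixed small radius is good, as we see by taking $G=R^{-1/2}(w-w(x))$ and using (A). Suppose that $\rho\geq r$ is good, and let $z$ be given by Lemma \ref{finite} on $B(x,\rho)$. By the Claim there is a moderate map $p$ with $p(x)=0$ and $|z-p|\leq R^2$ on $U\cap\{|G|\leq R^{a/2}\}$. Put
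$$G'=\big(R^{-a/2}G,\ (R\rho)^{-1/2}p\big).$$
On $B(x,R)$ we have $|G'|\leq C(R^{a/2}+(R/\rho)^{1/2})$, which is at most a positive power of $R$. On the component of $\{|G'|<1\}$ through $x$ we have $|z|<2(R\rho)^{1/2}$. By Lemma \ref{finite}(a), the radius $C\rho(R/\rho)^{\nu/2}$ is good. This step multiplies $\log(\rho/R)$ by $1-\nu/2$, up to an additive constant, so we reach $r$ after a bounded number of steps.
\end{proof}

\section{Harmonic vector fields}\label{sectharm}

A \emph{harmonic field} is a vector field $Y=\nabla^{1,0}h=\omega^{i\bar j}h_{\bar j}\partial_i$, where $h$ is a complex-valued harmonic function. It is locally bounded, and on $N^\circ$ it satisfies
\begin{equation}\label{bochner}
\dv Y=0,\qquad\Delta|Y|^2=|\nabla Y|^2+|\db Y|^2+\Ric(Y,\ov Y).
\end{equation}
Testing \eqref{bochner} with a cutoff function, for both $h$ and $\ov h$, gives the usual interior $L^2$ bound for $\nabla^2h$.

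\begin{defn}
Let $x\in N^\circ$ and $V\in T_xN$. A harmonic field $Y$ \emph{represents $V$ at scale $R$ with error $e$} if, for every holomorphic $f$ on $B(x,C_0R)$ with $|f|\leq R$, there is a holomorphic $g$ on $B(x,R)$ such that
$$\Big(\fint_{B(x,R)}|g-Yf|^2\Big)^{1/2}+|g(x)-df(V)|\leq e.$$
\end{defn}

We first show that a field which represents the zero vector decays. The reason is that otherwise it would be almost parallel, while its flow would almost fix $x$.

\begin{lem}\label{decay}
There are $c_0,\gamma\in(0,1)$ with the following property. Let $R_0\leq c_0$, and let $Y$ be a harmonic field on $B(x,R_0)$ with $|Y|\leq m$. If $Y$ represents $0$ with error $c_0m$ at all scales $c_0R_0\leq R\leq R_0/C_0$, then $|Y|\leq2^{-\gamma}m$ on $B(x,R_0/2)$.
\end{lem}
\begin{proof}
Rescale so that $R_0=m=1$, and write $B_\rho=B(x,\rho)$. Fix an integer $k>4/\nu$. We will choose a small uniform $\rho$. We write $o(1)$ for quantities that tend to zero with $c_0$ and $\gamma$ when $\rho$ is fixed. Suppose that the conclusion fails. By \eqref{bochner}, $1-|Y|^2\geq0$ becomes superharmonic after adding a nonnegative function of size $o(1)$, built from a potential of $\omega$. The weak Harnack inequality, followed by testing \eqref{bochner} with a cutoff function, gives
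\begin{equation}\label{parallel}
\int_{B_{1/4}}\big(1-|Y|^2+|\db Y|^2\big)=o(1).
\end{equation}

Let $Z_0=z$ be the map of Lemma \ref{finite} on $B_1$. For $j\leq k$, define $Z_{j+1}$ on a smaller ball by applying the definition of representation to each component of $Z_j$. On a ball of uniform radius we then have $|Z_j|+|\nabla Z_j|\leq C$ and $|Z_j(x)|=o(1)$, and $YZ_j-Z_{j+1}$ is $o(1)$ in $L^2$.

Choose $\tau_1=c\rho^{1/\nu}$ so that $U=U_{\tau_1}\subset B_\rho$, and put
$$\Psi=\Big(\sum_{j=0}^k\rho^j|Z_j|^2\Big)^{1/2},\qquad v(\tau)=\Vol(U\cap\{\Psi<\tau\}).$$
If $\rho$ is small, then by our choice of $k$
$$|Y\Psi|\leq\rho^{-1/2}\Psi+C\rho^{k/2}+o(1)\leq\rho^{-1/2}\Psi+\tau_1^2+o(1),$$
where the last term is measured in $L^2$. Also $\Psi\leq Cd_Z(x,\cdot)+o(1)$, so $v(\tau_1^2)\geq c\tau_1^{4n}$. Hence for small $\rho$ there is $\tau\in[2\tau_1^2,\tau_1]$ with $v(\tau)\leq2^{4n+1}v(\tau/2)$.

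Let $\chi=(1-\Psi/\tau)_+$ on $U$. It vanishes on $\partial U$ because $\Psi\geq|z|$, and $|Y\chi|\leq2\rho^{-1/2}+o(1)$. For $\vp'=\vp_{x,\rho}$ we have $|Y|^2=\ov Y(Y\vp')-(\nabla_{\ov Y}Y)\vp'$. Integrating by parts, and using \eqref{stein} and \eqref{parallel}, we get
$$\tfrac14v(\tau/2)-o(1)\leq\int_U\chi^2|Y|^2=-\int_U\ov Y(\chi^2)\,Y\vp'+o(1)\leq C\rho^{1/2}v(\tau)+o(1).$$
This is a contradiction if we first choose $\rho$ small, and then $c_0$ and $\gamma$.
\end{proof}

Lemma \ref{decay} turns a crude bound at every scale into a uniform bound.

\begin{prop}\label{chain}
Let $0<\kappa<1$, $\eta=\gamma\kappa/9$ and $r_*>0$. There are $C,\alpha>0$ with the following property. Let $V\in T_xN^\circ$ with $|V|_N\leq2$. Suppose that for every $0<r\leq r_*$:
\begin{itemize}
\item[$(*)_r$] there is a harmonic field on $B(x,r)$, bounded by $r^{-\eta}$, which represents $V$ with error $r^\kappa$ at all scales $r^{1+\kappa}\leq R\leq r/C_0$.
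\end{itemize}
Then $|V|\leq C|V|_N^\alpha$.
\end{prop}
\begin{proof}
We may assume that $r_*$ is small and $V\neq0$. By Proposition \ref{runge}, a holomorphic function bounded by $1$ on $B(x,R)$ satisfies $|df(V)|\leq R^{-K}|V|_N$. Put
$$r_0=\min\big(r_*,|V|_N^{1/(2K+1)}\big),\qquad r_{j+1}=r_j^{1+\kappa/3}.$$
Choose $Y_j$ as in $(*)_{r_j}$. If $r_0<r_*$, the bound on $df(V)$ allows us to take $Y_0=0$. In either case, $m_j=\sup_{B(x,r_{j+1})}|Y_j|$ satisfies $m_0\leq Cr_0^\eta$.

The field $Y_{j+1}-Y_j$ is bounded by $2r_j^{-2\eta}$ on $B(x,r_{j+1})$. It represents $0$ with error $2r_j^\kappa$ at all scales between $r_j^{1+\kappa}$ and $r_{j+1}/C_0$. Since $c_0r_{j+2}\geq r_j^{1+\kappa}$, we can apply Lemma \ref{decay} at the dyadic radii between $r_{j+1}$ and $r_{j+2}$, and we find
$$\sup_{B(x,r_{j+2})}|Y_{j+1}-Y_j|\leq C\big(r_j^{\gamma\kappa/3-2\eta}+r_j^\kappa\big)\leq Cr_j^\eta.$$
Thus $m_{j+1}\leq m_j+Cr_j^\eta$, and so $m_j\leq Cr_0^\eta$ for all $j$.

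Finally, $\omega$ is smooth at $x$, so near $x$ there is a holomorphic $f$ with $f(x)=0$, $df(V)=|V|$ and $|\nabla f|\leq C$. For large $j$, representation by $Y_j$ at scale $r_{j+1}$ and the mean value inequality give $|V|\leq C(m_j+r_j^\kappa)\leq Cr_0^\eta$.
\end{proof}

\section{Bounded derivations}\label{sectder}

\subsection{Ultrapowers}
We fix a countably incomplete ultrafilter and write ${}^*\C$, ${}^*N$ and so on for ultrapowers; see \cite{Go}. Functions and sets on ${}^*N$ are internal, that is, given by families of ordinary ones. So all the previous results transfer, with the same constants. We use two further facts. A countable decreasing sequence of nonempty internal sets has nonempty intersection (saturation). An internal set which contains all positive infinitesimals contains an interval $(0,r_*]$ with $r_*>0$ standard (overspill).

We write $a\preceq b$ if $|a|\leq C'|b|$ for some standard $C'$, which need not be uniform. The finite elements $\mathcal{O}=\{a\preceq1\}$ form a valuation ring of the algebraically closed field ${}^*\C$, with residue field $\C$.

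\begin{defn}
A \emph{bounded derivation} is a $\C$-linear derivation $\delta:\F\to{}^*\C$ such that $\delta a\preceq a$ for all $a\in\F$. Here $\C\subset\F\subset{}^*\C$ is a subfield of finite transcendence degree over $\C$.
\end{defn}

The next lemma is a variant of standard facts on valued differential fields, cf.\ \cite[Chapter 6]{ADH} and \cite{Te}.

\begin{lem}\label{extend}
For every $y\in{}^*\C$, a bounded derivation on $\F$ extends to a bounded derivation on $\F(y)$.
\end{lem}
\begin{proof}
We first check that the unique extension of $\delta$ to the algebraic closure of $\F$ is bounded. The valuation ring of the henselization $\F^h$ is a union of localizations of \'etale algebras over $\mathcal{O}\cap\F$, so $\delta$ maps it into $\mathcal{O}$. Every element of $\F^h$ is a unit of this ring times an element of $\F$, so $\delta$ is bounded on $\F^h$. The residue field is algebraically closed of characteristic zero. Hence every finite extension of $\F^h$ is a tower of extensions $\F'\subset\F'(a)$, where $a^p\in\F'$ for a prime $p$ and the value of $a$ is not a value of $\F'$ \cite[Chapter 5]{EP}. We have $\delta a=a\,\delta(a^p)/(pa^p)\preceq a$, and the nonzero terms of a sum $\sum_{i<p}c_ia^i$ have distinct values. So boundedness passes from $\F'$ to $\F'(a)$.

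We may now assume that $\F$ is algebraically closed and $y\notin\F$. Rational functions of $y$ factor into linear ones, so it suffices to choose $\delta y$ in all the sets
$$I_a=\{t\in{}^*\C\ |\ t-\delta a\preceq y-a\},\qquad a\in\F.$$
If $y-a'\preceq y-a$, then $\delta a'-\delta a\preceq a'-a\preceq y-a$, and so $I_{a'}\subset I_a$. The value group of $\F(y)$ has finite rational rank, hence is countable. So either there is a smallest $I_a$, or there is a cofinal sequence $I_{a_j}$ with each $(y-a_{j+1})/(y-a_j)$ infinitesimal. In the second case the internal disc $\{|t-\delta a_{j+1}|\leq|y-a_j|\}$ lies between $I_{a_{j+1}}$ and $I_{a_j}$, and saturation gives a common point.
\end{proof}

From now on, polynomials have standard degree and coefficients in ${}^*\C$. We tacitly extend $\delta$ by Lemma \ref{extend} whenever finitely many new numbers appear. If $f$ is a polynomial, or a finite combination of standard rational functions, then $\delta f$ is obtained by applying $\delta$ to its coefficients. If $y\in{}^*N^\circ$, applying $\delta$ to the coordinates of $y$ gives a tangent vector $\xi=\delta y\in T_yN$. For $f$ regular at $y$, the chain rule gives
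\begin{equation}\label{key}
(\delta f)(y)+df(\xi)=\delta(f(y))\preceq f(y).
\end{equation}
The vector $\xi$ depends on the extension, and the implied constant depends on $y$. We will use \eqref{key} to prove pointwise inequalities between internal functions, in which this constant is replaced by a fixed infinite number. Such inequalities hold at all points, and can be integrated.

\subsection{Two preliminary estimates}
Choose the coordinates so that $dw=dw_1\wedge\dots\wedge dw_n$ does not vanish identically on $N_a$. Choose a nonzero standard polynomial $b$ which vanishes on $D$ and on the zeros of $dw$, with $|b|\leq1/2$ on our bounded set. Define $\phi$ by $\omega^n=e^{-\phi}|dw|^2$. By (A), (C) and the \L ojasiewicz inequality, on our bounded set we have
\begin{equation}\label{bbounds}
|\phi|\leq C\log\frac1{|b|},\qquad\omega\leq|b|^{-K}\omega_N,\qquad\int|b|^{-c}\omega^n\leq C.
\end{equation}

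\begin{lem}\label{logder}
If $b(y)\neq0$ and $\xi=\delta y$, then $\xi\phi\preceq\log(1/|b(y)|)+|\xi|$.
\end{lem}
\begin{proof}
Take a standard log resolution of $(N_a,\{b=0\})$ which is an isomorphism over $\{b\neq0\}$. Take algebraic local coordinates $x_i$, adapted to the boundary and centered at the standard part of the lift of $y$. By \eqref{key}, $dx_i(\xi)=a_ix_i(y)$ with $a_i$ finite. The disc $t\mapsto(e^{a_it}x_i(y))_i$, $|t|<1$, has derivative $\xi$ at the origin, and $|b|$ varies on it by a finite factor. The function $\phi+\lambda\vp_a$ is a potential of $\theta$, so by (B) its Laplacian is bounded on $\{|t|<1/2\}$. By \eqref{bbounds}, its derivative at the origin is $\preceq\log(1/|b(y)|)$. Finally, $\vp_a$ is Lipschitz.
\end{proof}

Fix $x\in{}^*N^\circ$. For infinitesimal $r>0$ and for $A\geq1$, consider the property
$$H(r,A):\qquad\sup_{B(x,r)}|\delta f|\preceq\frac Ar\sup_{B(x,C_0r)}|f|,$$
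required for all bounded derivations $\delta$ and all polynomials $f$ with coefficients in the domain of $\delta$.

\begin{lem}\label{start}
$H(r,r^{-K})$ holds for every infinitesimal $r$.
\end{lem}
\begin{proof}
We have $|\delta y|_N\preceq1$, so \eqref{key} and \eqref{bbounds} give $|\delta f|\leq r^{-1}(|f|+|b|^{-K}|\nabla f|)$ on $B(x,2r)$. Now apply the gradient estimate to $f$, the mean value inequality with a small exponent to $|\delta f|$, and the integral bound in \eqref{bbounds}.
\end{proof}

\subsection{From derivations to harmonic fields}
The following is the main step of the paper.

\begin{prop}\label{core}
There is a uniform $\kappa_0\in(0,1)$ such that, if $H(r,A)$ holds, then for every small standard $\eta>0$:
\begin{itemize}
\item[(a)] $H(r^{1+\kappa_0},Ar^{-\eta})$ holds;
\item[(b)] if $V=\delta x$ for a bounded derivation $\delta$, there is a harmonic field on $B(x,r^{1+\eta})$, bounded by $Ar^{-\eta}$, which represents $V$ with error $Ar^{\kappa_0}$ at all scales $r^{1+\kappa_0}\leq R\leq r^{1+\eta}/C_0$.
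\end{itemize}
\end{prop}
\begin{proof}
Fix $\delta$ and put $\ve=r$. We replace $\omega$ by $r^{-2}\omega$, and we multiply $V$, $\delta$ and all extensions of $\delta$ by $r/A$. Write $B_\rho$ for the new balls centered at $x$. Now $\delta a\preceq\ve a$, we have $\Ric=-\lambda\ve^2\omega+\theta$, and $\sup_{B_1}|\delta f|\preceq\sup_{B_{C_0}}|f|$.

We write $a\lesssim a'$ if $a\leq\ve^{-C\eta}a'$ for a uniform $C$. This absorbs all finite constants and powers of $\log\ve$. It suffices to prove the proposition with $C\eta$ in place of $\eta$. Fix a large uniform exponent $A_1$. By Proposition \ref{runge}, for $\ve\leq\tau\leq\ve^{-3\eta}$, a holomorphic function bounded by $1$ on $B(y,\tau)$ is within $\ve^{2A_1}$ of a polynomial on $B(y,\ve^{2\eta}\tau)$.

\medskip
{\bf Step 1: a meromorphic vector field.}
Take the map of Lemma \ref{finite} on the ball of radius $\ve^{-3\eta}$, and let $z$ be a polynomial approximation to it on $B_{2C_0}$. Then $|z|+|\nabla z|\leq C$ on $B_{C_0}$, so $|\delta z|\lesssim1$ on $B_1$. Put
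$$J=|dz_1\wedge\dots\wedge dz_n|,\qquad\psi=\log J^2+\lambda\ve^2\vp_1-C\leq0,\qquad\ell=\log\ve,$$
where $\vp_1$ is the potential \eqref{stein} on $B_1$. Then $\psi$ is psh, and Lemma \ref{finite}(b) gives
\begin{equation}\label{sublevel}
\Vol(\{\psi<\log t\}\cap B_1)\lesssim t^\beta\qquad\text{for }t\geq\ve^{A_1}.
\end{equation}
By Lemma \ref{finite}(a), the component through $x$ of $\{|z|<\ve^{C\eta}\}$ lies in $B_{1/8}$. So there is a cutoff $\zeta$, which is a function of $|z|$ on this component and zero elsewhere, and which equals $1$ on a ball $B_{\rho_0}$ with $\rho_0\gtrsim1$.

Define a holomorphic vector field $W$ on $N^\circ\cap\{J\neq0\}$ by
$$Wz_i=-\delta z_i,\qquad1\leq i\leq n.$$
On $B_1$ we have $|W|\lesssim1/J$ and $|W\zeta|\lesssim1$. Applying \eqref{key} to $z$ shows that $|\xi-W|\lesssim\ve/J$ at $y$, for $\xi=\delta y$. Applying \eqref{key} to any polynomial $p$, we then get
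\begin{equation}\label{approx}
|\delta p+Wp|\lesssim\ve\big(|p|+|\nabla p|/J\big).
\end{equation}

\medskip
{\bf Step 2: $W$ acts boundedly on holomorphic functions.}
Let $y\in B_{1/4}$ and $\ve^2\leq\tau\leq1/4$. We claim that for a polynomial $p$,
\begin{equation}\label{bddp}
|p|\leq1\text{ on }B(y,\tau)\quad\Longrightarrow\quad|\delta p|\lesssim\tau^{-K}\text{ on }B(y,\tau/4).
\end{equation}
Indeed, $|\delta p|\lesssim(\tau J)^{-1}$ on $B(y,\tau/2)$ by \eqref{approx}. By \eqref{sublevel}, the infimum of $|\psi|$ on this ball is at most $C\log(\ve^{-\eta}/\tau)$. By the weak Harnack inequality, so is its $L^{p_0}$ average. The mean value inequality for the subharmonic function $\log^+|\delta p|$ now gives \eqref{bddp}.

Next, let $\tau\geq\ve$, and let $f$ be holomorphic on $B(y,\tau)$ with $|f|\leq1$. Where $\psi\geq\ell$ we have $J\geq c\ve^{1/2}$. Approximating $f$ by a polynomial, and using \eqref{approx} and \eqref{bddp}, we obtain
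\begin{equation}\label{bddf}
|Wf|(y)\lesssim\tau^{-K}\qquad\text{if }\psi(y)\geq\ell.
\end{equation}

\medskip
{\bf Step 3: the divergence of $W$ is small.}
Write $dz_1\wedge\dots\wedge dz_n=j\,dw$, so that $J^2$ is a constant multiple of $|j|^2e^\phi$. Since $\delta$ commutes with $d$ and kills $dw$, the definition of $W$ gives $\mathcal{L}_W(j\,dw)=-(\delta j)\,dw$. Therefore, at a point $y$ with $b(y)J(y)\neq0$,
$$\dv W=-\frac{\delta j+Wj}{j}-W\phi=-\frac{\delta j+\xi j}{j}-\xi\phi+(\xi-W)\log J^2.$$
By \eqref{key} the first term is $\preceq\ve$. Lemma \ref{logder}, after our rescaling, bounds the second by $\ve(\log(1/|b|)+|\xi|)$. Hence on $B_1$
$$|\dv W|\lesssim\frac\ve J\Big(\log\frac1{|b|}+|\nabla\psi|\Big).$$
By \eqref{bbounds} and Jensen's inequality, $\|\log|b|\|_{L^2(B_1)}\leq C|\ell|$. Caccioppoli's inequality for the subharmonic function $(\psi-\ell)_+$ bounds $\nabla\psi$. We conclude that
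\begin{equation}\label{div}
\int_{B_{1/2}\cap\{\psi>\ell\}}|\nabla\psi|^2\lesssim1,\qquad\int_{B_{1/2}\cap\{\psi>\ell\}}|\dv W|^2\lesssim\ve.
\end{equation}

\medskip
{\bf Step 4: cutting off the poles.}
Since $W$ is holomorphic, $W\ov WG=G_{i\bar j}W^i\ov{W^j}$ for every function $G$. For $G=\frac12(\psi-\ell)_+^2$, this is at least $|W\psi|^2$ on $\{\psi>\ell\}$. Also $\ov WG$ vanishes outside that set, and $|\ov WG|\leq|\ell||W\psi|$. Integrating by parts,
$$\int_{\{\psi>\ell\}}\zeta^2|W\psi|^2\leq\int\zeta^2W\ov WG=-\int\big(W(\zeta^2)+\zeta^2\dv W\big)\ov WG.$$
By Cauchy-Schwarz and \eqref{div}, the left side is $\lesssim1$.

Let $\chi$ be a cutoff function of $\psi-\ell$, equal to $0$ for $\psi\leq\ell$ and to $1$ for $\psi\geq\ell+1$. We have just shown that $\|\zeta W\chi\|_{L^2}\lesssim1$. Now integrate $\zeta^2\chi^2W\ov W\vp_1=\zeta^2\chi^2|W|^2$ by parts in the same way, using $|\ov W\vp_1|\leq C|W|$. This gives $\|\zeta\chi W\|_{L^2}\lesssim1$. Together with \eqref{sublevel} and \eqref{div}, on $B_{\rho_0}$ we obtain
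\begin{equation}\label{cut}
\|\chi W\|_{L^2}+\|\nabla\chi\|_{L^2}\lesssim1,\qquad\|\nabla\chi\|_{L^1}+\|\dv(\chi^2W)\|_{L^1}\lesssim\ve^{\beta/2}.
\end{equation}

\medskip
{\bf Step 5: the harmonic function.}
The function $u=W\vp_1$ satisfies $\nabla^{1,0}u=W$ and $|u|\leq C|W|$. We need a better bound near the poles. Let $y\in B_{\rho_0}$ with $\psi(y)\geq\ell$, let $\ve^{1/2}\leq\tau\leq1/4$, and let $\vp'$ be the potential \eqref{stein} on $B(y,\tau)$. The power of $L$ which defines $\vp'$ is a multiple of the one which defines $\vp_1$. So $\vp_1-\vp'=a\log|F|^2$, where $F$ is a nonvanishing holomorphic function and $a\asymp\tau^2$. Since $\vp_1-\vp'$ is uniformly Lipschitz, $|F/F(y)|\leq C$ on $B(y,\tau^2)$. Applying \eqref{bddf} to $F/F(y)$, and using $|\nabla\vp'|\leq C\tau$, we get
$$|u(y)|\lesssim\tau^{-K}+\tau|W(y)|.$$

Put $v=\chi^2u$ and $X=\chi^2W$, so that $\nabla^{1,0}v=X+X'$ with $X'=u\nabla^{1,0}\chi^2$. By \eqref{cut} we have $\|X'\|_{L^1}\lesssim\tau^{-K}\ve^{\beta/2}+\tau$. Choosing $\tau$ to be a small power of $\ve$, we obtain
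\begin{equation}\label{small}
\|X'\|_{L^1(B_{\rho_0})}+\|\dv X\|_{L^1(B_{\rho_0})}\lesssim\ve^\mu.
\end{equation}
Here and below $\mu>0$ is a uniform exponent, which may decrease from line to line.

The function $v$ is bounded and $\db v\in L^2$, so $v\in W^{1,2}_{\rm loc}$, and $\Delta v=\dv X+\dv X'$ weakly. Let $\mathbf{1}$ be the characteristic function of $B_{\rho_0/2}$, and let $v'\in W_0^{1,2}(B_{\rho_0})$ solve
$$\Delta v'=\mathbf{1}\dv X+\dv(\mathbf{1}X').$$
Pair this equation with the solutions of Dirichlet problems whose right side is bounded by $1$. These solutions are uniformly bounded, and uniformly Lipschitz on $B_{\rho_0/2}$. So \eqref{small} gives $\|v'\|_{L^1}\lesssim\ve^\mu$. The function $h=v-v'$ is harmonic on $B_{\rho_0/2}$, and $\|h\|_{L^1}\lesssim1$ by \eqref{cut}. Hence $|\nabla h|\lesssim1$ on $B_{\rho_0/4}$. We put $Y=\nabla^{1,0}h=X+X'-\nabla^{1,0}v'$.

\medskip
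{\bf Step 6: conclusion.}
Let $\ve^{\kappa_0}\leq R\leq\rho_0/(4C_0)$, and let $f$ be holomorphic on $B_{C_0R}$ with $|f|\leq1$. Since $Wf$ is holomorphic, $\db(Xf)=Wf\,\db\chi^2$. Apply Lemma \ref{dbar} with $T=|\ell|$, and use \eqref{sublevel} and \eqref{bddf}. We obtain a holomorphic function $g$ on $B_{4R}$ with
\begin{equation}\label{g}
\|g-Xf\|_{L^2(B_{4R})}\lesssim\ve^\mu R^{-K}.
\end{equation}

We next replace $X$ by $Y$. For a Lipschitz function $\varrho$ supported in $B_{3R}$, we have $\int\varrho\,(\nabla^{1,0}v')f=-\int v'\,(\nabla^{1,0}\varrho)f$, because $f$ is holomorphic. So $\mathcal{E}=g-Yf$ satisfies
$$\Big|\int\varrho\,\mathcal{E}\Big|\lesssim\ve^\mu R^{-K}\,\mathrm{Lip}(\varrho).$$
By the gradient estimate and \eqref{bochner}, $\sup|\mathcal{E}|+\|\nabla\mathcal{E}\|_{L^2}\lesssim R^{-K}$ on $B_{7R/2}$. Regularize $\mathcal{E}$ by averaging over balls of radius $t=\ve^{\mu/2}$ and using a Lipschitz partition of unity. By the Poincar\'e inequality, the result $\mathcal{E}_t$ satisfies $\|\mathcal{E}-\mathcal{E}_t\|_{L^2}\lesssim tR^{-K}$ and $\mathrm{Lip}(\mathcal{E}_t)\lesssim t^{-1}R^{-K}$ on $B_{3R}$. Taking for $\varrho$ a cutoff function times $\ov{\mathcal{E}_t}$ gives, with a smaller $\mu$,
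\begin{equation}\label{gY}
\|g-Yf\|_{L^2(B_{2R})}\lesssim\ve^\mu R^{-K}.
\end{equation}

Suppose that $f$ is a polynomial. Writing $Xf+\delta f=\chi^2(Wf+\delta f)+(1-\chi^2)\delta f$, and using \eqref{sublevel}, \eqref{approx}, \eqref{bddp} and \eqref{g}, we see that $\|g+\delta f\|_{L^2(B_{2R})}\lesssim\ve^\mu R^{-K}$. With \eqref{gY} and the mean value inequality, this gives
\begin{equation}\label{concla}
\sup_{B_R}|\delta f|\lesssim R^{-1}+\ve^\mu R^{-K}.
\end{equation}

For general $f$, let $p$ be a polynomial which approximates $f$ on $B_{\ve^{2\eta}R}$, with $dp(x)=df(x)$. The same argument on a slightly smaller ball gives $|g(x)+(\delta p)(x)|\lesssim\ve^\mu R^{-K}$. If $V=\delta x$, then \eqref{key} gives $(\delta p)(x)+df(V)\preceq\ve$, and so
\begin{equation}\label{conclb}
|g(x)-df(V)|\lesssim\ve^\mu R^{-K}.
\end{equation}
The exponents $\mu$ and $K$ are uniform, so we can choose $\kappa_0$ such that $\ve^\mu R^{-K-n}\leq\ve^{2\kappa_0}$ whenever $R\geq\ve^{\kappa_0}$. Undoing the rescaling, \eqref{concla} proves (a), while \eqref{gY} and \eqref{conclb} prove (b).
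\end{proof}

\begin{cor}\label{rep}
Let $x\in{}^*N^\circ$, and let $V=\delta x$ for a bounded derivation $\delta$. Then $|V|\leq C'|V|_N^\alpha$ for some standard $C',\alpha>0$.
\end{cor}
\begin{proof}
Let $r$ be infinitesimal. For a standard integer $l$, put $r_0=r^{(1+\kappa_0)^{-l}}$. Starting from Lemma \ref{start} at $r_0$ and applying Proposition \ref{core}(a) $l$ times, we obtain $H(r,r_0^{-K}r^{-l\eta'})$ for every standard $\eta'>0$. Taking $l$ large and then $\eta'$ small shows that $H(r,r^{-\eta''})$ holds for all infinitesimal $r$ and all standard $\eta''>0$.

Now let $\kappa=\kappa_0/2$ and $\eta=\gamma\kappa/9$. Proposition \ref{core}(b), applied at the radius $r^{1/(1+\eta'')}$ with $\eta''$ small, shows that $(*)_r$ holds for every infinitesimal $r$. This is an internal property of $r$, so by overspill it holds for all $r\leq r_*$, with $r_*>0$ standard. Since $|V|_N$ is finite, we may divide $\delta$ by a standard constant and assume that $|V|_N\leq2$. Proposition \ref{chain} now applies.
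\end{proof}

\section{The conical bound}\label{sectproof}

\begin{proof}[Proof of Theorem \ref{interp}]
Suppose that the theorem fails. Any finite set $\mathcal{F}$ of resolutions is dominated by a single resolution $\pi'$, and then $|\cdot|_\pi\leq C|\cdot|_{\pi'}$ for $\pi\in\mathcal{F}$. So for every nonempty $\mathcal{F}$ and every integer $j\geq2$ there is a vector $V\in TN^\circ$ with
$$\max_{\pi\in\mathcal{F}}|V|_\pi=1,\qquad|V|>j|V|_N^{1/j}.$$
Take an ultrafilter on the directed set of pairs $(\mathcal{F},j)$ which contains all tails. It is countably incomplete. In the ultrapower we obtain $x\in{}^*N^\circ$ and $V\in T_xN$ such that
\begin{equation}\label{bad}
|V|_\pi\leq1\ \text{ for all standard }\pi,\qquad|V|>j|V|_N^{1/j}\ \text{ for all standard }j\geq 2.
\end{equation}
Write $\sigma=\sigma(x)$. Since $|V|\leq\sigma^{-K}|V|_N$, it follows that $\sigma$ is infinitesimal and that $|V|_N\geq\sigma^{2K}$. Choose an affine chart in which $x$ has finite coordinates.

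Let $p$ be a standard polynomial and $l$ a standard positive integer. The ideal generated by $\mathcal{I}_D^l$ and the homogenization of $p$ is cosupported in $D$, so it becomes principal on some resolution $\pi$. There, $p$ is locally a holomorphic multiple of a monomial generator of this ideal, and the generator is $\preceq|p|+\sigma^l$. From $|V|_\pi\leq1$ we therefore get
\begin{equation}\label{almost}
dp(V)\preceq|p(x)|+\sigma^l.
\end{equation}

We remove the term $\sigma^l$ by a negligible perturbation. Consider the valuation ring $\mathcal{O}'$ of all $a$ with $|a|\leq\sigma^{-l}$ for some standard $l$. Its maximal ideal $\mathfrak{m}$ consists of all $a$ with $|a|\leq\sigma^l$ for every standard $l$. Let $\F'$ be a maximal subfield of $\mathcal{O}'$ containing $\C$. It is algebraically closed, because $\mathcal{O}'$ is integrally closed in ${}^*\C$. By maximality, it maps isomorphically onto $\mathcal{O}'/\mathfrak{m}$. This gives a $\C$-algebra homomorphism $\mathcal{O}'\to\F'$, $a\mapsto a'$, with $a-a'\in\mathfrak{m}$. Applying it to the coordinates of $x$ and $V$, we obtain $x'\in{}^*N^\circ$ and $V'\in T_{x'}N$, with $p(x')=p(x)'$ and $dp(V')=dp(V)'$.

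If $p(x')\neq0$, then $|p(x')|\geq\sigma^l$ for some standard $l$, and \eqref{almost} gives $dp(V')\preceq p(x')$. If $p(x')=0$, then \eqref{almost} gives $dp(V)\in\mathfrak{m}$, and so $dp(V')=0$. Thus $\delta(p(x'))=dp(V')$ defines a bounded derivation on the field $\C(w(x'))$, with $\delta x'=V'$. By Corollary \ref{rep},
$$|V'|\leq C'|V'|_N^\alpha$$
for standard $C'$ and $0<\alpha\leq1$. By Lemma \ref{moderate}, both $|V|-|V'|$ and $|V|_N-|V'|_N$ lie in $\mathfrak{m}$. Since $|V|_N\geq\sigma^{2K}$, we conclude that $|V|\preceq|V|_N^\alpha$, which contradicts \eqref{bad}.
\end{proof}

By Lemma \ref{adm}, this proves Theorem \ref{main} and the corresponding part of Theorem \ref{ke}.

\section{Hausdorff measure of subvarieties}\label{sectmeas}

We prove Theorem \ref{measure} for every admissible metric, which also completes the proof of Theorem \ref{ke}. We use Kirchheim's theorem \cite{Ki}. It says that a Lipschitz map $j$ from a Euclidean ball to a metric space has, at almost every point $a$, a seminorm $\|\cdot\|_a$ with $d(j(a),j(a+v))=\|v\|_a+o(|v|)$, and that the area formula holds with the Jacobian of this seminorm.

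\begin{proof}[Proof of Theorem \ref{measure}]
We use induction on $k$, the case $k=0$ being trivial. Let $\pi$ be the resolution in \eqref{cone}, and choose a $k$-dimensional subvariety of $\ti N$ which maps onto $S$. Outside a proper subvariety $S'$, we can then cover $S$ by countably many holomorphic charts $j=\pi\circ\ti j$ defined on balls in $\C^k$. We can arrange that $\ti j$ has relatively compact image in an open stratum $\{x_1=\dots=x_l=0\}$ of $(\ti N,E)$, within a coordinate chart. By induction, $\mathcal{H}^{2k}(S')=0$.

Define $j_t$ by replacing the first $l$ coordinates of $\ti j$ by a small constant $t\neq0$. These maps take values in $N^\circ$, and by \eqref{cone} the forms $j_t^*\omega$ are uniformly bounded. Hence the $j_t$ are uniformly Lipschitz for $d_Z$. They converge uniformly to $j$, so $j$ is Lipschitz and $S$ is rectifiable.

The local potentials of $\omega$ are continuous, so $j_t^*\omega$ converges weakly to the current $j^*\omega$, which therefore has bounded coefficients. Let $g_a$ be the associated quadratic form at $a$. For a fixed vector $v$ and small $\rho>0$,
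$$d_Z(j_t(a),j_t(a+\rho v))^2\leq\rho\int_0^\rho|v|^2_{j_t^*\omega}(a+\rho'v)\,d\rho'.$$
Integrate against a nonnegative test function of $a$, and let first $t$ and then $\rho$ tend to zero. This shows that $\|v\|_a^2\leq g_a(v,v)$ for almost every $a$ and all $v$.

To prove equality, let $a$ also be a Lebesgue point of $g$, and let $\ve>0$. By Theorem \ref{c0} there are arbitrarily small $r$, and potentials $\vp'$ on $B(j(a),r)$, with $|\vp'-d_Z(j(a),\cdot)^2/2|\leq\ve r^2$. Put $\rho=r/C$, where $C$ exceeds the Lipschitz constant of $j$. Since $\ddbar(\vp'\circ j)=j^*\omega$, Green's formula gives
$$\fint_{|v|=\rho}\vp'(j(a+v))-\vp'(j(a))=\frac12\fint_{|v|=\rho}g_a(v,v)+o(\rho^2).$$
The left side equals $\frac12\fint_{|v|=\rho}\|v\|_a^2+o(\rho^2)+O(\ve\rho^2)$. So $\|v\|_a^2$ and $g_a(v,v)$ have the same average on the unit sphere, and therefore they coincide.

By the area formula, $\mathcal{H}^{2k}$ agrees on $S\backslash S'$ with $(\omega|_S)^k/k!$. Since $\omega$ has bounded potentials, this Bedford-Taylor measure puts no mass on $S'$, and its total mass is $\frac1{k!}\int_S\omega_N^k$.
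\end{proof}

\end{document}
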